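\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bff}{\mathbf f}
\newcommand{\bF}{\mathbf F}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\bI}{\mathbb I}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Steady compressible flows in Lipschitz domains]
{Steady 3D viscous compressible flows in Lipschitz domains with
adiabatic exponent $\gamma\in[1,\infty)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary barotropic Navier--Stokes equations with the
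no-slip condition in a bounded three-dimensional domain whose boundary
is only Lipschitz. We construct a renormalized finite energy weak
solution for every adiabatic exponent $\gamma\geq1$, every bounded
force and every total mass. For such domains and forces, existence was
known for $\gamma>5/3$. The pressure and the kinetic energy density
belong to $L^s$ for all $s<8/7$, uniformly as $\gamma\to1$. Examples
show that the theorem fails for general bounded domains, and that it
fails in a ball if $\gamma<2/3$.
\end{abstract}

\maketitle

\section{Introduction}

Let a bounded domain $\Omega\subset\R^3$ contain a viscous gas of
total mass $M>0$, driven by a force $\bff\in L^\infty(\Omega)$. In a
steady barotropic flow with no slip at the wall, the density
$\varrho\geq0$ and the velocity $\bu$ solve the problem
\begin{subequations}\label{NS}
\begin{gather}
\dv(\varrho\bu)=0\quad\text{in }\Omega,\\
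\dv(\varrho\bu\otimes\bu)+\nabla p=\dv\bS(\bu)+\varrho\bff
\quad\text{in }\Omega,\\
\bu=0\quad\text{on }\partial\Omega,\qquad\int_\Omega\varrho\,dx=M,
\end{gather}
\end{subequations}
where
\begin{equation*}
\bS(\bu)=\mu\Big(\nabla\bu+\nabla\bu^\top-\frac23\dv\bu\,\bI\Big)
+\nu\dv\bu\,\bI,\qquad p=\varrho^\gamma .
\end{equation*}
The viscosities are constants with $\mu>0$ and $\nu+\mu/3>0$.

A pair $(\bu,\varrho)$ is a \emph{finite energy weak solution} if
$\bu\in W^{1,2}_0(\Omega)$, the density $\varrho\geq0$ has integral
$M$, the functions $p$ and $\varrho|\bu|^2$ are integrable, and
\begin{gather}
\label{mom}
\int_\Omega\big(\varrho\bu\otimes\bu:\nabla\bxi+p\dv\bxi
-\bS(\bu):\nabla\bxi+\varrho\bff\cdot\bxi\big)\,dx=0,\\
\label{cont}
\int_\Omega\varrho\bu\cdot\nabla\zeta\,dx=0,\\
\label{energy}
\int_\Omega\bS(\bu):\nabla\bu\,dx\leq\int_\Omega\varrho\bff\cdot\bu\,dx
\end{gather}
for all $\bxi\in C^\infty_0(\Omega)$ and $\zeta\in C^\infty(\R^3)$.
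The solution is \emph{renormalized} if its extension by zero satisfies
\begin{equation}\label{ren}
\dv\big(b(\varrho)\bu\big)+\big(\varrho b'(\varrho)-b(\varrho)\big)\dv\bu=0
\quad\text{in }\mathcal D'(\R^3)
\end{equation}
for every $b\in C^1[0,\infty)$ that is constant for large arguments.

The large data theory of problem \eqref{NS} goes back to Lions
\cite{L}, who treated smooth domains and $\gamma>5/3$. Using the method
of Feireisl \cite{F}, Novo \& Novotn\'y \cite{NN1} reached $\gamma>3/2$
for potential forces. Later progress came from the estimates of the
Newtonian potential of the pressure due to Frehse, Goj \& Steinhauer
\cite{FGS} and Plotnikov \& Sokolowski \cite{PS}. They led to existence
for $\gamma>4/3$ in the work of Frehse, Steinhauer \& Weigant
\cite{FSW3}. The range $\gamma>1$ was obtained by Jiang \& Zhou
\cite{JZ} for periodic flows, by Jessl\'e \& Novotn\'y \cite{JN} for
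slip conditions, and by Plotnikov \& Weigant \cite{PW} for problem
\eqref{NS} in domains of class $C^2$. For $\gamma=1$, plane flows are
treated in \cite{FSW2} and a class of axisymmetric flows in \cite{FJ}.

The smoothness of the wall is essential to the proof in \cite{PW}. Its
boundary estimates use test fields directed along the gradient of the
distance to $\partial\Omega$, and they need the Hessian of the distance
to be bounded. This fails already for a cube. For general Lipschitz
domains, the best result known to us is that of Novo \& Novotn\'y
\cite{NN2}. It requires $\gamma>5/3$, or $\gamma>3/2$ if the force is
potential, whereas real gases have $\gamma\leq5/3$. Our main result
removes this restriction.

\begin{thm}\label{main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $\gamma\geq1$,
$\bff\in L^\infty(\Omega)$ and $M>0$. Then problem \eqref{NS} has a
renormalized finite energy weak solution which satisfies, for every
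$s\in(1,8/7)$,
\begin{equation}\label{mainest}
\|\bu\|_{W^{1,2}_0(\Omega)}+\|\varrho^\gamma\|_{L^s(\Omega)}
+\|\varrho|\bu|^2\|_{L^s(\Omega)}\leq c .
\end{equation}
The constant $c$ depends only on $s$, $\Omega$,
$\|\bff\|_{L^\infty(\Omega)}$, $M$, $\mu$, $\nu$ and an upper bound for
$\gamma$.
\end{thm}

Estimate \eqref{mainest} also improves on \cite{PW} in smooth domains.
The exponents obtained there are smaller than $33/32$ and tend to $1$
as $\gamma\to1$.

One may ask whether the assumptions on $\Omega$ and $\gamma$ can be
dropped altogether. Neither of them can.

\begin{thm}\label{non}
{\rm(i)} There are a bounded simply connected domain $\Omega$ and a
force $\bff$, smooth in a neighborhood of $\overline\Omega$, for which
problem \eqref{NS} has no finite energy weak solution for any
$\gamma>0$ and $M>0$.

{\rm(ii)} Let $\Omega$ be the unit ball, $\bff=-x/|x|$ and
$0<\gamma<2/3$. Then problem \eqref{NS} has no finite energy weak
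solution if $M$ is large.
\end{thm}

We leave the range $2/3\leq\gamma<1$ open. We also do not claim that
Lipschitz domains form the largest admissible class, or that $8/7$ is
the best exponent.

The solution in Theorem \ref{main} is a limit of solutions in smooth
domains $\Omega_n\subset\Omega$ with the pressure functions
\begin{equation}\label{Pn}
P_n(\varrho)=\varrho^{\gamma+1/n}+n^{-1}\varrho^4 .
\end{equation}
The main task is to estimate these solutions by constants that involve
only the Lipschitz character of the domain, see Section
\ref{sec:not}. The following theorem does this without using the
continuity equation or a constitutive law. It will be applied with
$p=1+P_n(\varrho)$.

\begin{thm}\label{apriori}
Let $\Omega$ be a bounded Lipschitz domain. Let
$\bu\in W^{1,2}_0(\Omega)$ and functions $\varrho$, $p$ satisfy
\eqref{mom} and \eqref{energy}. Assume that $p$ and $\varrho|\bu|^2$
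belong to $L^2(\Omega)$, and that for some number $p_0$
\begin{equation}\label{hyp}
0\leq\varrho\leq p,\qquad\int_\Omega\varrho\,dx=M,\qquad
|\{p\leq p_0\}|\geq|\Omega|/2 .
\end{equation}
Then for every $s\in(1,8/7)$,
\begin{equation}\label{apest}
\|\bu\|_{W^{1,2}_0(\Omega)}+\|p\|_{L^s(\Omega)}
+\|\varrho|\bu|^2\|_{L^s(\Omega)}\leq c,
\end{equation}
where $c$ depends only on $s$, $p_0$, $M$, $\mu$, $\nu$,
$\|\bff\|_{L^\infty(\Omega)}$ and the Lipschitz character of $\Omega$.
\end{thm}

The main new tool is a cut-off function $\chi$ built from the solution
itself. It vanishes on $\partial\Omega$ and equals $1$ wherever the
rescaled Dirichlet integral of $\bu$ is not small. At the remaining
points, which we call slow, the pressure is nearly constant and
dominates the kinetic energy (Section \ref{sec:slow}). Hence, where
$\nabla\chi\neq0$, the momentum flux
$\bT=\varrho\bu\otimes\bu+p\bI$ is nearly isotropic, and a fixed
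direction transversal to the wall can replace the normal. This gives an
$L^1$ bound for $\bT\nabla\chi$ (Section \ref{sec:cut}). The tensor
$\chi\bT$ can then be extended by zero and treated by a whole space
estimate (Section \ref{sec:kin}). Theorems \ref{apriori}, \ref{main}
and \ref{non} are proved in Sections \ref{sec:ap}, \ref{sec:lim} and
\ref{sec:non}.

\section{Notation. Auxiliary results}\label{sec:not}

{\bf Notation.} The ball of radius $r$ about the origin is $B_r$. For a
ball $B$, we write $kB$ for the concentric ball with $k$ times the
radius. The mean value of $w$ over a set $E$ is $(w)_E$, and
$\|\cdot\|_s$ is the norm of $L^s$. We put
$d(x)=\operatorname{dist}(x,\partial\Omega)$.

A bounded domain $\Omega$ is Lipschitz if there are $r_0,L>0$ such that
every boundary point is the origin of Cartesian coordinates
$x=(x',x_3)$ in which
\begin{equation}\label{chart}
\Omega\cap B_{4r_0}=\{h>0\}\cap B_{4r_0},\qquad h(x)=x_3-g(x'),
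\end{equation}
with an $L$-Lipschitz function $g:\R^2\to\R$. In this situation
\begin{equation}\label{dh}
(1+L^2)^{-1/2}h\leq d\leq h\quad\text{in }\Omega\cap B_{2r_0}.
\end{equation}
We call $(r_0,L,\operatorname{diam}\Omega)$ the Lipschitz character of
$\Omega$.

In Sections \ref{sec:slow}--\ref{sec:ap} the functions
$\bu,\varrho,p$ are those of Theorem \ref{apriori}, and we set
\begin{gather*}
\bT=\varrho\bu\otimes\bu+p\bI,\qquad\bS=\bS(\bu),\qquad
e=\varrho|\bu|^2+p,\\
G=|\nabla\bu|^2+d^{-2}|\bu|^2,\qquad
D=\int_\Omega|\nabla\bu|^2dx,\qquad K=\int_\Omega e\,dx .
\end{gather*}
Since $\bT\in L^2(\Omega)$, identity \eqref{mom} extends by density:
\begin{equation}\label{weak}
\int\bT:\nabla\bxi=\int\bS:\nabla\bxi-\int\varrho\bff\cdot\bxi
\qquad\text{for all }\bxi\in W^{1,2}_0(\Omega).
\end{equation}

{\bf Auxiliary results.} We use two classical inequalities in Lipschitz
domains. The first is the Hardy inequality \cite{N}, which gives
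\begin{equation}\label{hardy}
\int_\Omega G\,dx\leq cD .
\end{equation}
The second is the dual form of the Bogovskii lemma
\cite[Section III.3]{Ga}. For $1<s<\infty$, $s'=s/(s-1)$ and
$w\in L^s(\Omega)$, it states that
\begin{equation}\label{necas}
\|w-(w)_\Omega\|_s\leq c\,\sup\Big\{\int_\Omega w\dv\bxi\,dx:\
\bxi\in C_0^\infty(\Omega),\ \|\nabla\bxi\|_{s'}\leq1\Big\}.
\end{equation}
Both constants depend on $\Omega$ only through its Lipschitz character.

The approximate solutions are supplied by the theory of Lions, see
\cite[Chapter 6]{L}, \cite[Chapter 4]{NS} and \cite[Lemma 3]{PW}.

\begin{lem}\label{approx}
Let $\Omega$ be a bounded smooth domain, $\bff\in L^\infty(\Omega)$ and
$M>0$. Let $p=\varrho^\kappa+\delta\varrho^4$ with $\kappa>1$ and
$\delta\in(0,1]$. Then problem \eqref{NS} with this pressure has a
renormalized finite energy weak solution with $p\in L^2(\Omega)$. In
particular, $\varrho\in L^8(\Omega)$ and
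$\varrho|\bu|^2\in L^2(\Omega)$.
\end{lem}

The next lemma is a well known trace inequality, cf.\
\cite[Chapter 7]{AH} and \cite[Lemma 4]{PW}.

\begin{lem}\label{trace}
Let $m\in L^2(\R^3)$ be nonnegative and compactly supported, and let
$\int m(x)|x-z|^{-1}dx\leq A$ for all $z\in\R^3$. Then
\[
\int mw^2dx\leq2A\int|\nabla w|^2dx\qquad\text{for all }w\in W^{1,2}(\R^3).
\]
\end{lem}

\begin{proof}
We may assume that $A>0$ and $w\in C_0^\infty(\R^3)$. The function
$V=A+(4\pi|x|)^{-1}*m$ satisfies $-\Delta V=m$ and $A\leq V\leq2A$.
Hence
\[
\int\frac{mw^2}{V}=\int\Big(\frac{2w\nabla w\cdot\nabla V}{V}
-\frac{w^2|\nabla V|^2}{V^2}\Big)\leq\int|\nabla w|^2 .\qedhere
\]
\end{proof}

\section{Kinetic energy estimate in the whole space}\label{sec:kin}

Serre \cite{S} showed that a nonnegative symmetric tensor whose
divergence is a measure gains integrability. He did so by testing it
with optimal transport maps. Our tensors also have a viscous term in
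their divergence, so we need test fields whose gradients are small in
$L^2$. The following lemma, proved in the Appendix, adapts Serre's idea
to this situation.

\begin{lem}\label{field}
For every compact set $E\subset B_{1/2}$ there is a Lipschitz field
$\bxi$ on $\R^3$ such that $\nabla\bxi$ is symmetric and nonnegative
a.e., $\dv\bxi\geq3/4$ a.e.\ in $E$, and
\[
\|\bxi\|_{L^\infty(B_{1/2})}+\|\nabla\bxi\|_{L^2(B_{1/2})}\leq c|E|^{1/4}
\]
with an absolute constant $c$.
\end{lem}

In the next proposition $\bS$ is an arbitrary matrix field.

\begin{prop}\label{kin}
Let $\bv\in W^{1,2}(\R^3)$, and let $\varrho,p,\bS,\bF$ vanish outside
a ball of radius $R$. Assume that $0\leq\varrho\leq p$, that
$p+\varrho|\bv|^2\in L^1(\R^3)$, and that for some $\Lambda>0$
\begin{equation}\label{kin1}
\dv(\varrho\bv\otimes\bv+p\bI)=\dv\bS+\bF\ \text{ in }\mathcal D'(\R^3),
\qquad\|\bS\|_2+\|\bF\|_1\leq\Lambda .
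\end{equation}
Let $0<t\leq1$, $1<s<8/(8-t)$, and suppose that
\[
H:=\big(\Lambda^{-1}\|\varrho\|_1\big)^{1-t}\|\nabla\bv\|_2^2\leq H_0 .
\]
Then
\begin{equation}\label{kin2}
\|\varrho|\bv|^2\|_s\leq c\,\Lambda H^{1/2},
\end{equation}
where $c$ depends only on $R$, $s$, $t$ and $H_0$.
\end{prop}

\begin{proof}
Dividing $\varrho,p,\bS,\bF$ by $\Lambda$, we may assume that
$\Lambda=1$. We may also assume that $H>0$. Let $B$ be the ball in the
statement. By mollification, \eqref{kin1} can be tested with any
Lipschitz field $\bxi$, and
\begin{equation}\label{kin3}
\int\big(\varrho\bv\otimes\bv:\nabla\bxi+p\dv\bxi\big)
\leq\|\nabla\bxi\|_{L^2(B)}+\|\bxi\|_{L^\infty(B)} .
\end{equation}
Both terms on the left are nonnegative if $\nabla\bxi\geq0$. The fields
of Lemma \ref{field}, rescaled to $B$, therefore give
\begin{equation}\label{kin4}
\int_E\varrho\leq\int_Ep\leq c|E|^{1/4}
\end{equation}
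for compact sets $E\subset B$, and hence for all measurable sets.

Next, take $\bxi=(x-z)/\max(r,|x-z|)$. Its gradient is nonnegative,
equals $r^{-1}\bI$ for $|x-z|<r$, and is bounded by $c|x-z|^{-1}$. Thus
\begin{equation}\label{kin5}
\int_{|x-z|<r}\varrho|\bv|^2\leq cr\qquad\text{for all }z\in\R^3,\ r>0 .
\end{equation}

Fix $N>0$ and put $E=\{\varrho|\bv|^2>N\}$. We claim that
\[
\int_E\frac{N\,dx}{|x-z|}\leq c\log(2+N)\qquad\text{for all }z\in\R^3 .
\]
The ball $|x-z|<(2+N)^{-1/2}$ contributes at most $c$. By
\eqref{kin5}, so does each dyadic shell between this ball and the
sphere $|x-z|=1$. The region $|x-z|>1$ contributes at most
$\int\varrho|\bv|^2\leq c$. This proves the claim.

The Cauchy inequality, Lemma \ref{trace} and \eqref{kin4} now yield
\begin{align*}
(N|E|)^2&\leq\Big(\int_E(N\varrho)^{1/2}|\bv|\Big)^2
\leq\int_E\varrho\ \int_EN|\bv|^2\\
&\leq c\,\|\varrho\|_1^{1-t}|E|^{t/4}\log(2+N)\,\|\nabla\bv\|_2^2
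=cH|E|^{t/4}\log(2+N).
\end{align*}
With $N=\tau H^{1/2}$ this becomes
\[
\big|\{\varrho|\bv|^2>\tau H^{1/2}\}\big|
\leq c\big(\tau^{-2}\log(2+\tau)\big)^{4/(8-t)} .
\]
The left side is also at most $|B|$. Multiplying by $\tau^{s-1}$ and
integrating over $\tau>0$, we obtain \eqref{kin2}.
\end{proof}

\section{Slow points. Local pressure estimate}\label{sec:slow}

For $x\in\Omega$, let $B(x)$ be the ball with center $x$ and radius
$d(x)/8$.

\begin{definition}
A point $x\in\Omega$ is $\varepsilon$-slow if
\[
d(x)\|\bff\|_\infty\leq\varepsilon\qquad\text{and}\qquad
\int_{4B(x)}G\leq\varepsilon^2d(x).
\]
\end{definition}

In the following estimate, the pressure on the right is averaged over
the same ball as the left side. This matters because the larger ball
$4B(x)$ may contain points that are not slow.

\begin{prop}\label{slow}
There is an absolute constant $\varepsilon_0>0$ with the following
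property. Let $x$ be $\varepsilon$-slow with
$\varepsilon\leq\varepsilon_0$, let $B=B(x)$, and let $1<s<8/7$. Then
\begin{equation}\label{slow1}
\Big(\big(\varrho|\bu|^2+|p-(p)_B|\big)^s\Big)_B^{1/s}
\leq C\Big(\varepsilon\,(p)_B+\big(|\bS|^2\big)_{4B}^{1/2}\Big),
\end{equation}
where $C$ depends only on $s$.
\end{prop}

\begin{proof}
Map $B$ onto $B_1$ by a translation and a dilation. Keep the values of
$\varrho,p,\bu,\bS$ and multiply $\bff$ by the radius of $B$. Identity
\eqref{weak} then holds for $\bxi\in W_0^{1,2}(B_4)$; the relation
between $\bS$ and $\bu$ will not be used. Since $x$ is slow,
\begin{equation}\label{slow2}
\|\bu\|_{W^{1,2}(B_4)}+\|\bff\|_{L^\infty(B_4)}\leq C\varepsilon .
\end{equation}
Denote the new variable by $y$ and put $\sigma=\|\bS\|_{L^2(B_4)}$.

\emph{Step 1.} We prove, with an absolute constant $C$, that
\begin{equation}\label{doubling}
\int_{B_2}e\leq C\Big(\int_{B_1}p+\sigma\Big).
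\end{equation}
Apply the weak type maximal inequality to the function
$r\mapsto\int_{\partial B_r}|\nabla\bu|^2$ on $(0,4)$. It gives a
radius $R\in(3,4)$ such that
\begin{equation}\label{shell}
\int_{R-\delta<|y|<R}|\nabla\bu|^2\leq C\varepsilon^2\delta
\qquad\text{for all }\delta>0 .
\end{equation}
Set
\[
w=(R^2-|y|^2)_+,\qquad X=\int pw^{32},\qquad Y=\int\varrho|\bu|^2w^{33}.
\]
The field $\bxi=-w^{33}y$ has the gradient
$66w^{32}y\otimes y-w^{33}\bI$. For small $\varepsilon_0$ we have
$|\varrho\bff\cdot\bxi|\leq pw^{33}$, so \eqref{weak} implies
\[
\int pw^{32}\big(66|y|^2-4w\big)\leq Y+C\sigma .
\]
Since $w\leq16$, the bracket is at least $2$ outside $B_1$. Therefore
\begin{equation}\label{X}
X\leq C\Big(\int_{B_1}p+Y+\sigma\Big).
\end{equation}

To estimate $Y$, cover $B_R$ by balls $U_j$ with centers $y_j$ and
radii $r_j=(R-|y_j|)/4$, so that the balls $2U_j$ have bounded overlap.
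On $2U_j$ the function $w$ is comparable to $r_j$. Take
$\eta\in C_0^\infty(2U_j)$ with $0\leq\eta\leq1$, $\eta=1$ on $U_j$ and
$|\nabla\eta|\leq C/r_j$. For any $z\in\R^3$, the field
$(y-z)/|y-z|$ has a nonnegative gradient and divergence $2/|y-z|$.
Substituting its product with $\eta$ into \eqref{weak}, we get
\[
\int_{U_j}\frac{\varrho\,dy}{|y-z|}\leq\int_{U_j}\frac{p\,dy}{|y-z|}
\leq C\Big(r_j^{-1}\int_{2U_j}e+\sigma\Big).
\]
The function $\bu-(\bu)_{U_j}$ extends from $U_j$ to an element of
$W^{1,2}(\R^3)$ whose Dirichlet integral is at most
$C\int_{U_j}|\nabla\bu|^2$. By \eqref{shell}, the latter quantity is at
most $C\varepsilon^2r_j$. Moreover,
\[
|(\bu)_{U_j}|^2\leq|U_j|^{-1/3}\|\bu\|_{L^6(B_4)}^2\leq C\varepsilon^2r_j^{-1}.
\]
Hence Lemma \ref{trace} gives
\[
\int_{U_j}\varrho|\bu|^2\leq C\varepsilon^2r_j^{-1}\int_{U_j}p
+C\varepsilon^2\int_{2U_j}e+C\sigma\int_{U_j}|\nabla\bu|^2 .
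\]
We multiply by $r_j^{33}$ and sum over $j$. The result is
\[
Y\leq C\varepsilon^2(X+Y+\sigma).
\]
For small $\varepsilon_0$, this and \eqref{X} bound $X+Y$ by the right
side of \eqref{doubling}. Since $w\geq5$ on $B_2$, estimate
\eqref{doubling} follows.

\emph{Step 2.} Choose cut-off functions $\eta\in C_0^\infty(B_2)$ and
$\tilde\eta\in C_0^\infty(B_4)$ with values in $[0,1]$, equal to $1$ on
$B_1$ and $B_2$ respectively. Then
\[
\dv(\eta\bT)=\dv(\eta\bS)+\bF,\qquad
\bF=\eta\varrho\bff+(\bT-\bS)\nabla\eta .
\]
By \eqref{doubling}, Proposition \ref{kin} applies to $\eta\varrho$,
$\eta p$ and $\bv=\tilde\eta\bu$, with $t=1$,
$\Lambda=C((p)_{B_1}+\sigma)$ and $H\leq C\varepsilon^2$. (If
$\Lambda=0$, there is nothing to prove.) Thus
\[
\|\varrho|\bu|^2\|_{L^s(B_1)}\leq C\varepsilon\big((p)_{B_1}+\sigma\big).
\]
Finally, $W_0^{1,s'}(B_1)$ embeds into $L^\infty(B_1)$, because $s'>3$.
So \eqref{weak} and inequality \eqref{necas} for the ball give
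\[
\|p-(p)_{B_1}\|_{L^s(B_1)}\leq C\big(\|\varrho|\bu|^2\|_{L^s(B_1)}
+\sigma+\|\varrho\bff\|_{L^1(B_1)}\big)
\leq C\big(\varepsilon(p)_{B_1}+\sigma\big).
\]
The last two estimates are \eqref{slow1} in the rescaled variables.
\end{proof}

\section{Estimates near the boundary. The cut-off function}\label{sec:cut}

In this section $C$ denotes constants that depend only on $L$. The
constants $c$ may depend on $\varepsilon$, $\mu$, $\nu$,
$\|\bff\|_\infty$ and the Lipschitz character.

\begin{prop}\label{cut}
For every $\varepsilon>0$ there is a function
$\chi\in W_0^{1,2}(\Omega)\cap C(\Omega)$ with $0\leq\chi\leq1$ such
that all points of the set $\{\chi<1\}$ are $\varepsilon$-slow, and
\begin{equation}\label{cut1}
\int_\Omega|\nabla\chi|^2\leq c(1+D),\qquad
\int_\Omega e\,|\nabla\chi|\leq c(1+D+K).
\end{equation}
\end{prop}

The statement becomes stronger as $\varepsilon$ decreases, so we may
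assume that $\varepsilon\leq\varepsilon_0$ and that $\varepsilon$ is
small in terms of $L$. The three lemmas below concern a single chart
\eqref{chart}. We fix $\zeta\in C_0^\infty(B_{r_0})$ with
$0\leq\zeta\leq1$ and $|\nabla\zeta|\leq c$.

{\bf Blocks.} Let $h_i=128^{-i}h_0$ for $i\geq0$. A square of level
$i$ is a closed square of side $h_i$ with vertices in $h_i\mathbb Z^2$.
A square $Q$ of level $i\geq1$ lies in exactly one square of level
$i-1$, called its parent. We write $h_Q=h_i$ and
\begin{gather*}
W^-(Q)=\{x:\ x'\in Q,\ h_{i+1}\leq h(x)\leq h_i\},\\
W^+(Q)=\{x:\ x'\in Q,\ h_i\leq h(x)\leq h_{i-1}\},\\
W(Q)=W^-(Q)\cup W^+(Q).
\end{gather*}
Let $\mathcal Q_i$ be the family of squares of level $i$ for which
$W(Q)$ meets $\spt\zeta$, and let
$\mathcal Q=\bigcup_{i\geq1}\mathcal Q_i$. We fix $h_0$, depending only
on $r_0$, $L$, $\varepsilon$ and $\|\bff\|_\infty$, so that
$h_0\|\bff\|_\infty\leq\varepsilon$ and $W(Q)\subset B_{2r_0}$ for all
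$Q\in\mathcal Q$. By \eqref{dh},
\begin{equation}\label{dW}
C^{-1}h_Q\leq d\leq\min(Ch_Q,h_0)\quad\text{on }W(Q).
\end{equation}
For $Q\in\mathcal Q$, put
\[
W^*(Q)=\bigcup_{x\in W(Q)}4B(x),\qquad G_Q=\int_{W^*(Q)}G,\qquad
\sigma_Q^2=h_Q^{-3}\int_{W^*(Q)}|\bS|^2 .
\]
If $x\in W^*(Q)$, then $h_Q$ is comparable to $d(x)$ and
$\operatorname{dist}(x',Q)\leq Ch_Q$. So each point belongs to at most
$C$ of the sets $W^*(Q)$, and \eqref{hardy} implies
\begin{equation}\label{sumG}
\sum_{Q\in\mathcal Q}\big(G_Q+h_Q^3\sigma_Q^2\big)\leq cD .
\end{equation}

\begin{lem}\label{block}
Let $Q\in\mathcal Q$, and let all points of $W(Q)$ be
$\varepsilon$-slow. Then there is a number $p_Q\geq0$ such that
\begin{equation}\label{block1}
\int_{W(Q)}\big(\varrho|\bu|^2+|p-p_Q|\big)
\leq Ch_Q^3(\varepsilon p_Q+\sigma_Q).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{dW}, the set $W(Q)$ is covered by at most $C$ balls
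$\frac12B(x_j)$ with $x_j\in W(Q)$. Put $m_j=(p)_{B(x_j)}$ and
$p_Q=\max_jm_j$. Proposition \ref{slow} with $s=9/8$ gives
\begin{equation}\label{block2}
\int_{B(x_j)}\big(\varrho|\bu|^2+|p-m_j|\big)
\leq Ch_Q^3(\varepsilon p_Q+\sigma_Q).
\end{equation}
If $\frac12B(x_j)$ meets $\frac12B(x_k)$, then
$|B(x_j)\cap B(x_k)|\geq h_Q^3/C$, and \eqref{block2} yields
$|m_j-m_k|\leq C(\varepsilon p_Q+\sigma_Q)$. Since $W(Q)$ is connected,
any two balls of the cover are joined by a chain of at most $C$ such
pairs. Hence $|m_j-p_Q|\leq C(\varepsilon p_Q+\sigma_Q)$ for all $j$.
Summing \eqref{block2} over $j$, we obtain \eqref{block1}.
\end{proof}

{\bf Construction in a chart.} Let $A\geq1$ be a number to be chosen.
For $i\geq1$, define the following functions on $\R^2$:
\begin{gather*}
\Phi_i(x')=\frac{\exp(-|x'|/h_i)}{2\pi h_i^2},\qquad
F_i=\frac A{h_i}\sum_{Q\in\mathcal Q_i}G_Q\mathbf 1_Q,\\
\omega_i=\sum_{j\geq i}64^{j-i}\,\Phi_i*\Phi_{i+1}*\dots*\Phi_j*F_j .
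\end{gather*}
Since $\int\Phi_i=1$ and $64^{j-i}h_j=2^{i-j}h_i$, we have
\begin{equation}\label{sumomega}
\sum_{i\geq1}\frac1{h_i}\int_{\R^2}\omega_i
=A\sum_{i\geq1}\sum_{j\geq i}2^{i-j}\sum_{Q\in\mathcal Q_j}G_Q\leq cAD .
\end{equation}
The definition and the identity $|\nabla\Phi_i|=\Phi_i/h_i$ show that
\begin{equation}\label{rec}
\omega_i=\Phi_i*(64\,\omega_{i+1}+F_i),\qquad
|\nabla\omega_i|\leq\omega_i/h_i .
\end{equation}
If $x',y'\in Q\in\mathcal Q_i$, then
$\Phi_i(x'-y')\geq1/(26h_i^2)$, because $2\pi\exp(\sqrt2)<26$.
Consequently,
\begin{equation}\label{alpha}
\alpha_Q:=\min_Q\omega_i\geq2\,(\omega_{i+1})_Q+\frac{AG_Q}{26\,h_Q}.
\end{equation}
Call a square $Q\in\mathcal Q$ \emph{active} if $\alpha_Q<1$. An
active square has $G_Q\leq26h_Q/A$. In view of \eqref{dW}, we can fix
$A=C\varepsilon^{-2}$ so that
\begin{equation}\label{actslow}
\text{all points of $W(Q)$ are $\varepsilon$-slow whenever $Q$ is active.}
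\end{equation}

Put $a_0=1$ and $a_i=\min(1,\omega_i)$ for $i\geq1$. Define $\psi$ on
$\{h>0\}$ by setting $\psi=1$ for $h\geq h_0$ and
\[
\psi(x)=\frac{h(x)-h_{i+1}}{h_i-h_{i+1}}\,a_i(x')
+\frac{h_i-h(x)}{h_i-h_{i+1}}\,a_{i+1}(x')
\qquad\text{for }h_{i+1}\leq h(x)\leq h_i .
\]
This function is locally Lipschitz, and $0\leq\psi\leq1$. By
\eqref{rec},
\begin{equation}\label{gradpsi}
|\nabla\psi|+\psi/h\leq C(a_i+a_{i+1})/h_i
\qquad\text{for }h_{i+1}<h<h_i .
\end{equation}
We square this inequality, integrate, and use $a_i^2\leq\omega_i$ for
$i\geq1$. Together with \eqref{sumomega} and \eqref{dh}, this gives
\begin{equation}\label{psiH1}
\int_{\Omega\cap B_{2r_0}}\big(|\nabla\psi|^2+d^{-2}\psi^2\big)\leq c(1+D).
\end{equation}
In particular, $\zeta\psi\in W_0^{1,2}(\Omega)$.

To each active square $Q$ of level $i$ we assign a cell $V(Q)$ and a
weight $\beta_Q\leq1$:
\[
\big(V(Q),\beta_Q\big)=
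\begin{cases}
\big(W(Q),1\big)&\text{if $a_{i-1}\equiv1$ on the parent of $Q$},\\
\big(W^-(Q),\alpha_Q\big)&\text{otherwise}.
\end{cases}
\]
The next lemma says that, on average over each cell, the derivative of
$\psi$ in the direction $x_3$ controls its full gradient.

\begin{lem}\label{cells}
The cells are disjoint up to null sets and cover
$\{\psi<1\}\cap\spt\zeta$. For every active square $Q$,
\begin{equation}\label{cells1}
|\nabla\psi|\leq C\beta_Q/h_Q\ \text{ a.e.\ in }V(Q),\qquad
\int_{V(Q)}\partial_3\psi\geq\frac12\beta_Qh_Q^2 .
\end{equation}
Moreover,
\begin{equation}\label{cells2}
\sum_{Q\ \mathrm{active}}\beta_Qh_Q\leq c(1+D).
\end{equation}
\end{lem}

\begin{proof}
The sets $W^-(Q)$ are disjoint up to null sets, and so are the sets
$W^+(Q)$. The set $W^+(Q)$ can overlap $W^-(Q')$ only if $Q'$ is the
parent of $Q$. If $W^+(Q)$ is part of a cell, then this parent is not
active. Hence the cells do not overlap.

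Let $x\in\spt\zeta$, $\psi(x)<1$ and $h_{i+1}\leq h(x)\leq h_i$. Take
a square $Q$ of level $i+1$ containing $x'$, and let $Q'$ be its
parent. If $a_i\not\equiv1$ on $Q'$, then $i\geq1$, the square $Q'$ is
active, and $x\in W^-(Q')\subset V(Q')$. Otherwise $a_{i+1}(x')<1$, so
$Q$ is active and $x\in W^+(Q)\subset V(Q)$.

Now let $Q$ be an active square of level $i$. By \eqref{alpha}, we have
$(a_{i+1})_Q\leq\alpha_Q/2\leq1/2$. If $V(Q)=W(Q)$, then the gradient
bound follows from \eqref{gradpsi}, and
\[
\int_{V(Q)}\partial_3\psi=\int_Q(1-a_{i+1})\,dx'\geq\frac12h_Q^2 .
\]
If $V(Q)=W^-(Q)$, we use that $a_i\geq\alpha_Q$ on $Q$ and get
\[
\int_{V(Q)}\partial_3\psi=\int_Q(a_i-a_{i+1})\,dx'\geq\frac12\alpha_Qh_Q^2 .
\]
By \eqref{rec}, $\max_Q\omega_j\leq C\min_Q\omega_j$ for $j=i,i+1$.
Hence $a_i+a_{i+1}\leq C\alpha_Q$ on $Q$, and \eqref{gradpsi} again
gives the gradient bound.

It remains to prove \eqref{cells2}. If $\beta_Q=\alpha_Q$, then
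$\beta_Qh_Q\leq h_i^{-1}\int_Q\omega_i$. If $\beta_Q=1$ and $i\geq2$,
then $\omega_{i-1}\geq1$ on $Q$, so
$\beta_Qh_Q\leq128\,h_{i-1}^{-1}\int_Q\omega_{i-1}$. The family
$\mathcal Q_1$ has at most $c$ members. Thus \eqref{cells2} follows
from \eqref{sumomega}.
\end{proof}

\begin{lem}\label{flux}
If $\varepsilon$ is small in terms of $L$, then
\[
\int_\Omega\zeta e\,|\nabla\psi|\leq c(1+D+K).
\]
\end{lem}

\begin{proof}
Let $\mathbf e_3=(0,0,1)$ and
\[
J=(\bT\mathbf e_3)\cdot\nabla\psi=p\,\partial_3\psi+\varrho u_3\,\bu\cdot\nabla\psi .
\]
Let $Q$ be active. By \eqref{actslow}, Lemma \ref{block} applies to
$Q$. Writing $p=p_Q+(p-p_Q)$ and using \eqref{cells1}, we find
\begin{align*}
\int_{V(Q)}J&\geq\beta_Qh_Q^2\Big(\frac12p_Q-C\varepsilon p_Q-C\sigma_Q\Big),\\
\int_{V(Q)}e|\nabla\psi|&\leq C\beta_Qh_Q^2(p_Q+\sigma_Q).
\end{align*}
Assume that $C\varepsilon\leq1/4$. Eliminating $p_Q$, we obtain
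\[
\int_{V(Q)}e|\nabla\psi|\leq C_1\int_{V(Q)}J+C\beta_Qh_Q^2\sigma_Q,
\]
with the same constant $C_1$ for all $Q$. Multiply this inequality by
the value $\zeta_Q$ of $\zeta$ at some point of $V(Q)$. Since
$|\zeta-\zeta_Q||\nabla\psi|\leq c$ on $V(Q)$, it follows that
\[
\int_{V(Q)}\zeta e|\nabla\psi|\leq C_1\int_{V(Q)}\zeta J
+c\int_{V(Q)}e+C\beta_Qh_Q^2\sigma_Q .
\]
We sum over the active squares. The series converge absolutely, because
$e$ and $\zeta\nabla\psi$ are in $L^2(\Omega)$. By Lemma \ref{cells},
$\zeta\nabla\psi=0$ a.e.\ outside the cells. Furthermore,
\eqref{cells2} and \eqref{sumG} give
\[
\sum\beta_Qh_Q^2\sigma_Q\leq\Big(\sum\beta_Qh_Q\Big)^{1/2}
\Big(\sum h_Q^3\sigma_Q^2\Big)^{1/2}\leq c(1+D).
\]
Therefore
\[
\int_\Omega\zeta e|\nabla\psi|\leq C_1\int_\Omega\zeta J+c(1+D+K).
\]
Finally, take $\bxi=\zeta\psi\mathbf e_3$ in \eqref{weak}. By
\eqref{psiH1} and the inequality $\varrho\leq e$,
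\[
\int_\Omega\zeta J=\int_\Omega\big(\bS:\nabla\bxi-\varrho\bff\cdot\bxi
-\psi(\bT\mathbf e_3)\cdot\nabla\zeta\big)\leq c(1+D+K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Choose a smooth partition of unity $\zeta_0,\dots,\zeta_m$ on
$\overline\Omega$ such that $\zeta_0$ vanishes near $\partial\Omega$
and each $\zeta_j$, $j\geq1$, is supported in a ball of radius $r_0$
about a boundary point. We can arrange that $m\leq c$ and
$|\nabla\zeta_j|\leq c$. Let $\psi_j$ be the function constructed above
for $\zeta=\zeta_j$, and put
\[
\chi=\zeta_0+\sum_{j=1}^m\zeta_j\psi_j .
\]
Then $\chi\in W^{1,2}_0(\Omega)$ and
$|\nabla\chi|\leq c+\sum_j\zeta_j|\nabla\psi_j|$. So \eqref{cut1}
follows from \eqref{psiH1} and Lemma \ref{flux}. If $\chi(x)<1$, then
$\zeta_j(x)>0$ and $\psi_j(x)<1$ for some $j$. By Lemma \ref{cells} and
\eqref{actslow}, the point $x$ is $\varepsilon$-slow.
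\end{proof}

\section{Estimates for $\bu$ and $p$. Proof of Theorem \ref{apriori}}
\label{sec:ap}

In this section the constants $c$ depend only on the quantities listed
in Theorem \ref{apriori}. The energy inequality \eqref{energy} gives
\begin{equation}\label{DK}
\mu D\leq\|\bff\|_\infty\int_\Omega\varrho|\bu|\leq\|\bff\|_\infty M^{1/2}K^{1/2}.
\end{equation}

\begin{lem}\label{reduce}
Let $1<s<8/7$. There is $\varepsilon>0$, depending only on $s$ and the
Lipschitz character, such that the corresponding function $\chi$ of
Proposition \ref{cut} satisfies
\begin{equation}\label{reduce1}
\|e\|_s\leq c\big(1+D^{1/2}+\|\chi\varrho|\bu|^2\|_s\big).
\end{equation}
\end{lem}

\begin{proof}
The last condition in \eqref{hyp} implies
$(p)_\Omega\leq p_0+(2/|\Omega|)^{1/s}\|p-(p)_\Omega\|_s$. Since
$s'>3$ and $\|\varrho\bff\|_1\leq c$, inequality \eqref{necas} and
identity \eqref{weak} yield
\begin{equation}\label{reduce2}
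\|p\|_s\leq c_1\|\varrho|\bu|^2\|_s+c(1+D^{1/2}),
\end{equation}
where $c_1$ depends only on $s$ and the Lipschitz character.

By the Vitali lemma, the set $\{\chi<1\}$ is covered by balls
$U_j=B(x_j)$ with $\chi(x_j)<1$ such that the balls $\frac15U_j$ are
disjoint. The radius of $U_j$ is comparable to $d$ on $4U_j$, so the
overlap of the balls $4U_j$ is bounded by an absolute constant. The
points $x_j$ are $\varepsilon$-slow. Proposition \ref{slow} and the
H\"older inequality give, with $C$ depending only on $s$,
\[
\int_{\{\chi<1\}}(\varrho|\bu|^2)^s
\leq C\sum_j|U_j|\Big(\varepsilon^s(p)_{U_j}^s+\big(|\bS|^2\big)_{4U_j}^{s/2}\Big)
\leq C\varepsilon^s\|p\|_s^s+cD^{s/2}.
\]
Hence
\[
\|\varrho|\bu|^2\|_s\leq\|\chi\varrho|\bu|^2\|_s+C\varepsilon\|p\|_s+cD^{1/2}.
\]
All these norms are finite. We choose $\varepsilon\leq\varepsilon_0$
with $Cc_1\varepsilon\leq1/2$ and combine the last inequality with
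\eqref{reduce2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Fix $s\in(1,8/7)$ and take $\chi$ from Lemma \ref{reduce}. Extend all
functions by zero. For $\bxi\in C_0^\infty(\R^3)$, the field
$\chi\bxi$ is admissible in \eqref{weak}. Therefore
\[
\dv(\chi\bT)=\dv(\chi\bS)+\bF\ \text{ in }\mathcal D'(\R^3),\qquad
\bF=\chi\varrho\bff+(\bT-\bS)\nabla\chi .
\]
By \eqref{cut1} and \eqref{DK},
\[
\|\chi\bS\|_2+\|\bF\|_1\leq\Lambda:=c(1+K),
\]
where we take $c\geq1$. Thus $\chi\varrho$, $\chi p$ and $\bv=\bu$
satisfy condition \eqref{kin1} of Proposition \ref{kin}.

We first use this with $s=33/32$ and $t=1/4$, which is allowed because
$33/32<32/31$. By \eqref{DK}, $D\leq c\Lambda^{1/2}$, and so
\[
H\leq(M/\Lambda)^{3/4}D\leq c\Lambda^{-1/4}\leq c .
\]
Proposition \ref{kin} gives
$\|\chi\varrho|\bu|^2\|_s\leq c\Lambda^{7/8}$. Now \eqref{reduce1}
implies
\[
K\leq c\|e\|_s\leq c(1+K)^{7/8}.
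\]
Hence $K\leq c$ and $D\leq c$.

Now let $s\in(1,8/7)$ be arbitrary and take $t=1$. We already know that
$\Lambda\leq c$ and $H=D\leq c$. Proposition \ref{kin} and
\eqref{reduce1} give $\|e\|_s\leq c$, which proves \eqref{apest}.
\end{proof}

\section{Passage to the limit. Proof of Theorem \ref{main}}\label{sec:lim}

We follow the compactness method of Lions \cite{L} and Feireisl
\cite{F}. We give the details because the domains vary and the value
$\gamma=1$ is allowed.

There are smooth domains $\Omega_n\subset\Omega$ with uniformly
controlled Lipschitz character such that each compact subset of
$\Omega$ lies in $\Omega_n$ for large $n$, see
\cite[Theorem 1.12]{Ve}. Let $(\bu_n,\varrho_n)$ be the solution in
$\Omega_n$ given by Lemma \ref{approx} for the pressure \eqref{Pn}. We
extend it by zero and put $p_n=P_n(\varrho_n)$.

Adding a constant to the pressure does not change \eqref{mom}.
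Moreover, $\varrho_n\leq1+p_n$, and $\varrho_n\leq2M/|\Omega_n|$ on at
least half of $\Omega_n$. So Theorem \ref{apriori} applies with
$p=1+p_n$ and with $p_0$ independent of $n$. For each $s\in(1,8/7)$ we
obtain
\begin{equation}\label{unif}
\|\bu_n\|_{W_0^{1,2}(\Omega)}+\|p_n\|_s+\|\varrho_n^\gamma\|_s
+\|\varrho_n(1+|\bu_n|^2)\|_s\leq c .
\end{equation}

Along a subsequence, $\bu_n\to\bu$ weakly in $W_0^{1,2}(\Omega)$ and
a.e., and $\varrho_n$ generates a Young measure $Y_x$ on $[0,\infty)$.
We write $\overline b(x)=\int b(z)\,dY_x(z)$, and we denote by
$\varrho$ and $\overline p$ the weak limits of $\varrho_n$ and
$\varrho_n^\gamma$. The difference $p_n-\varrho_n^\gamma$ tends to zero
uniformly on $\{\varrho_n\leq k\}$, and the complement of this set has
measure at most $M/k$. By \eqref{unif}, $p_n-\varrho_n^\gamma\to0$ in
$L^1(\Omega)$.

The Egorov theorem implies the following rule. If $v_n\to v$ a.e.,
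$w_n\rightharpoonup w$ in $L^1$, and $v_nw_n$ is bounded in $L^r$ for
some $r>1$, then $v_nw_n\rightharpoonup vw$. It shows that
$\varrho_n\bu_n\rightharpoonup\varrho\bu$ and
$\varrho_n\bu_n\otimes\bu_n\rightharpoonup\varrho\bu\otimes\bu$. Hence
$\int\varrho=M$, identity \eqref{cont} holds, and \eqref{mom} holds
with $\overline p$ in place of $p$. Inequalities \eqref{energy} and
\eqref{mainest} follow by lower semicontinuity. It remains to prove
\eqref{ren} and the equality $\overline p=\varrho^\gamma$.

Let $T$ be a smooth concave function with $T(z)=z$ for $z\leq1$ and
$T(z)=2$ for $z\geq3$. Put $T_k(z)=kT(z/k)$. As $k\to\infty$, the
quantity $|T_k(y)-T_k(z)|$ increases to $|y-z|$.

Every pair satisfying \eqref{ren} also satisfies
\begin{equation}\label{zero}
\int_\Omega T_k(\varrho)\dv\bu\,dx=0 .
\end{equation}
Indeed, for $\delta\in(0,k)$ the function
$b(z)=-z\int_z^\infty\max(T_k(y),\delta)\,y^{-2}dy$ is admissible in
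\eqref{ren}, and $zb'-b=\max(T_k,\delta)$. It suffices to integrate
\eqref{ren} over $\R^3$ and let $\delta\to0$.

Introduce the numbers $\lambda=\nu+4\mu/3>0$ and
\[
I_k=\frac12\int_\Omega\iint(y^\gamma-z^\gamma)\big(T_k(y)-T_k(z)\big)
\,dY_x(y)\,dY_x(z)\,dx .
\]
Since $\gamma\geq1$, we have
\begin{equation}\label{Ik}
I_k\geq\frac12\int_\Omega\iint|T_k(y)-T_k(z)|^{\gamma+1}\,dY_x(y)\,dY_x(z)\,dx .
\end{equation}

\begin{lem}\label{evf}
For every $k$,
\begin{equation}\label{evf1}
I_k=-\lambda\int_\Omega\overline{T_k}\dv\bu\,dx .
\end{equation}
The variance $\mathcal V(x)=\frac12\iint|y-z|^2dY_x(y)\,dY_x(z)$ is
integrable over $\Omega$.
\end{lem}

\begin{proof}
Put $\theta_n=T_k(\varrho_n)-\overline{T_k}$ in $\Omega$ and
$\theta_n=0$ elsewhere. The fields $\bpsi_n=\nabla\Delta^{-1}\theta_n$
are bounded in $W^{1,q}(\Omega)$ for all $q<\infty$. They tend to zero
weakly, and hence uniformly. We test the momentum equation for
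$(\bu_n,\varrho_n)$ with $\eta\bpsi_n$, where
$\eta\in C_0^\infty(\Omega)$ and $n$ is large. All terms in which
$\bpsi_n$ is not differentiated tend to zero.

By the continuity equation,
$\mathbf w_n=(\varrho_n\bu_n\cdot\nabla)\bpsi_n$ equals
$\sum_j\partial_j(\varrho_nu_{n,j}\bpsi_n)$. Thus $\mathbf w_n\to0$ in
distributions. By \eqref{unif}, both $\mathbf w_n$ and
$|\bu_n||\mathbf w_n|$ are bounded in $L^r$ for some $r>1$. The rule
stated above shows that the convective term
$\int\eta\,\bu_n\cdot\mathbf w_n$ tends to zero.

For the viscous term we use $\curl\bpsi_n=0$ and the identity
\[
\int\bS(\bu_n):\nabla\bxi=\mu\int\curl\bu_n\cdot\curl\bxi
+\lambda\int\dv\bu_n\dv\bxi .
\]
We conclude that $\int\eta(p_n-\lambda\dv\bu_n)\theta_n\to0$. By
\eqref{unif}, this remains true for $\eta=1$. Since
$\int p_n\theta_n\to I_k$, we get
\begin{equation}\label{evf2}
I_k=\lambda\lim_{n\to\infty}\int_\Omega\theta_n\dv\bu_n\,dx .
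\end{equation}
Identity \eqref{zero} for $(\bu_n,\varrho_n)$ now gives \eqref{evf1}.

Let $\mathcal V_k$ be the variance of $T_k$ with respect to $Y_x$. Then
$\|\theta_n\|_2^2\to\int\mathcal V_k$. From \eqref{Ik}, \eqref{evf2}
and the inequality $a^2\leq1+a^{\gamma+1}$ for $a\geq0$, we obtain
\[
\int_\Omega\mathcal V_k\leq|\Omega|+I_k\leq|\Omega|
+c\Big(\int_\Omega\mathcal V_k\Big)^{1/2}.
\]
So these integrals are bounded independently of $k$. Since
$\mathcal V_k$ increases to $\mathcal V$, the lemma follows.
\end{proof}

\begin{lem}\label{renorm}
The limit $(\bu,\varrho)$ satisfies \eqref{ren}.
\end{lem}

\begin{proof}
Let $R_k$ be a weak limit point in $L^2$ of the sequence
$(T_k(\varrho_n)-\varrho_nT_k'(\varrho_n))\dv\bu_n$. Equation
\eqref{ren} for $(\bu_n,\varrho_n)$ gives
$\dv(\overline{T_k}\,\bu)=R_k$ in $\mathcal D'(\R^3)$. Let
$b\in C^1[0,\infty)$ be constant on $[N,\infty)$. Since
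$\overline{T_k}$ is bounded, the commutator lemma of DiPerna \& Lions
\cite{DL} yields
\begin{equation}\label{renk}
\dv\big(b(\overline{T_k})\bu\big)
+\big(\overline{T_k}\,b'(\overline{T_k})-b(\overline{T_k})\big)\dv\bu
=b'(\overline{T_k})R_k .
\end{equation}
Put $E_k=\{x\in\Omega:\overline{T_k}\leq N\}$. The function
$T_k-zT_k'$ vanishes on $[0,k]$ and takes values in $[0,2k]$. Therefore
\[
\|b'(\overline{T_k})R_k\|_1^2\leq c\int_{E_k}k^2\,Y_x\big([k,\infty)\big)\,dx .
\]
If $k\geq4N$ and $x\in E_k$, then $Y_x([0,2N])\geq1/2$ by the Chebyshev
inequality. It follows that
\[
k^2\,Y_x\big([k,\infty)\big)\leq8\iint_{\{y\geq k\}}|y-z|^2\,dY_x(y)\,dY_x(z).
\]
Since $\mathcal V\in L^1(\Omega)$, the right side tends to zero in
$L^1(\Omega)$ as $k\to\infty$. We also have $\overline{T_k}\to\varrho$
a.e. So we can let $k\to\infty$ in \eqref{renk}, which gives
\eqref{ren}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
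By Lemma \ref{renorm}, the limit satisfies \eqref{zero}. Hence
\eqref{evf1} can be written as
\[
I_k=\lambda\int_\Omega\big(T_k(\varrho)-\overline{T_k}\big)\dv\bu\,dx .
\]
The difference $T_k(\varrho)-\overline{T_k}$ tends to zero a.e. Its
modulus is at most
$\int|z-\varrho|\,dY_x(z)\leq\mathcal V^{1/2}\in L^2(\Omega)$. Thus
$I_k\to0$. By \eqref{Ik} and monotone convergence, $Y_x$ is a Dirac
mass for a.e.\ $x$. So $\overline p=\varrho^\gamma$, and the proof is
complete.
\end{proof}

\section{Nonexistence. Proof of Theorem \ref{non}}\label{sec:non}

In both examples the force is a gradient. The energy inequality then
forces the gas to be at rest, and no equilibrium has the prescribed
mass.

(i) Put $R(t)=1+1/\log t$ and consider the spiral channel
\[
\Omega=\{(r\cos t,\,r\sin t,\,x_3):\ t>3,\ R(t+\pi)<r<R(t),\ 0<x_3<1\}.
\]
Successive coils are separated by gaps, and they accumulate only at the
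cylinder $r=1$. Hence $\Omega$ is bounded and simply connected, and $t$
is a smooth function on $\Omega$. Its gradient
\[
\bff=\nabla t=(x_1^2+x_2^2)^{-1}(-x_2,x_1,0)
\]
is smooth in a neighborhood of $\overline\Omega$.

Suppose that $(\bu,\varrho)$ is a finite energy weak solution. If
$\phi\in C^\infty(\R)$ is constant for large arguments, then $\phi(t)$
is the restriction to $\Omega$ of a smooth function on $\R^3$. So
\eqref{cont} gives $\int\phi'(t)\varrho\bu\cdot\bff=0$. Letting $\phi'$
increase to $1$, we find that $\int\varrho\bu\cdot\bff=0$. By
\eqref{energy}, $\bu=0$.

The momentum equation now reads $\nabla p=p^{1/\gamma}\nabla t$. The
sections $t=\mathrm{const}$ are connected, so $p$ is a locally
absolutely continuous function of $t$ alone, and $p'=p^{1/\gamma}$.
Since $M>0$, this function is positive somewhere. Therefore
$p(t)\geq ct$ for large $t$, with $c>0$. For large $t_0$ we obtain
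\[
M=\frac12\int_3^\infty p^{1/\gamma}\big(R(t)^2-R(t+\pi)^2\big)\,dt
\geq c\int_{t_0}^\infty\frac{t^{1/\gamma}}{t\log^2t}\,dt=\infty,
\]
which is a contradiction.

(ii) Take $\zeta=(|x|^2+\delta)^{1/2}$ in \eqref{cont} and let
$\delta\to0$. As before, we get $\int\varrho\bu\cdot\bff=0$ and
$\bu=0$. Then $p$ is a function of $r=|x|$, and $p'=-p^{1/\gamma}$ on
$(0,1)$. If $p(r)>0$, then $p$ is positive on $(0,r]$, and there
$(p^{1-1/\gamma})'=1/\gamma-1$. Hence
$\varrho^{\gamma-1}\geq(1/\gamma-1)r$ wherever $\varrho>0$, that is,
\[
\varrho(x)\leq\big((1/\gamma-1)|x|\big)^{-1/(1-\gamma)} .
\]
For $\gamma<2/3$ the right side is integrable over the unit ball. There
is no solution if $M$ exceeds its integral.\qed

\appendix
\section{Proof of Lemma \ref{field}}

Put $\delta=|E|^{1/4}$. If $\delta=0$ we take $\bxi=0$, and if
$\delta>1/4$ we take $\bxi=x$. Let $0<\delta\leq1/4$. Choose a
continuous compactly supported function $q_0$ with $0\leq q_0\leq1$,
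$q_0=1$ on $E$ and $\int q_0\leq2\delta^4$. Set $q=\delta^3+q_0$. We
construct $\bxi$ so that
\begin{equation}\label{A1}
0\leq\nabla\bxi\leq\bI,\qquad\det\nabla\bxi\geq q\,\det(\bI-\nabla\bxi).
\end{equation}

We use the following facts, see \cite[Theorems 2.12 and 4.8]{V1} and
\cite[Theorem 14.25]{V2}. Let $m$ be a bounded positive density on
$B_1$, and let $|B_R|=\int m$. By Brenier's theorem, there is a unique
gradient $\nabla\phi$ of a convex function that pushes $m\,dy$ forward
to Lebesgue measure on $B_R$. The function $\phi$ can be taken convex
and $R$-Lipschitz on $\R^3$. By the theorems of Alexandrov and McCann,
at a.e.\ $y\in B_1$ the subdifferential $\partial\phi$ is
differentiable, and its derivative satisfies $\det\nabla^2\phi(y)=m(y)$.

\emph{Step 1. A fixed point.} Let $\mathcal C$ be the set of maps
$\tau\in L^2(B_1;\R^3)$ with $|\tau|\leq2$. For $\tau\in\mathcal C$,
let $\mathcal B(\tau)$ be the Brenier map of the density
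$m_\tau(y)=q(y+\tau(y))$. Since $\delta^3\leq m_\tau\leq2$, the range
of $\mathcal B$ lies in the set of gradients of $2$-Lipschitz convex
functions. This set is a compact subset of $\mathcal C$.

If $\tau_n\to\tau$ in $L^2$, then $m_{\tau_n}\to m_\tau$ in $L^1$.
Every limit point of $\mathcal B(\tau_n)$ is then the gradient of a
convex function and pushes $m_\tau\,dy$ forward to Lebesgue measure on
the corresponding ball. By uniqueness, it equals $\mathcal B(\tau)$. So
$\mathcal B$ is continuous, and the Schauder theorem gives a fixed
point $\tau=\nabla\phi$. It satisfies
\begin{equation}\label{A2}
\det\nabla^2\phi(y)=q\big(y+\nabla\phi(y)\big)\ \text{ a.e.\ in }B_1,
\qquad|B_R|=\int_{B_1}q\big(y+\nabla\phi(y)\big)\,dy .
\end{equation}

\emph{Step 2. The field $\bxi$.} Let $\bxi$ be the gradient of the
Moreau envelope $\min_y(\phi(y)+|x-y|^2/2)$, and let
$\Theta(x)=x-\bxi(x)$ be the point at which the minimum is attained.
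Both maps are $1$-Lipschitz. The matrix $\nabla\bxi$ is symmetric, and
$0\leq\nabla\bxi\leq\bI$. Moreover,
\[
\bxi(x)\in\partial\phi(\Theta(x)),\qquad|\bxi|\leq R,\qquad
\Theta\big(y+\nabla\phi(y)\big)=y .
\]
By the last identity, the preimage of a Borel set $Z$ under
$y\mapsto y+\nabla\phi(y)$ lies in $\Theta(Z)$. Its measure is
therefore at most $|Z|$. Hence
$\int_{B_1}q_0(y+\nabla\phi)\leq2\delta^4$, and \eqref{A2} gives
\begin{equation}\label{A3}
R\leq\delta+\delta^2<1/2 .
\end{equation}

We now verify the second inequality in \eqref{A1} a.e.\ in $B_{1-R}$.
The map $\Theta$ sends this ball into $B_1$. Let $Z\subset B_1$ be a
Borel null set outside which $\partial\phi$ is differentiable and the
equation in \eqref{A2} holds. If $\bxi$ is differentiable at $x$ and
$y=\Theta(x)\notin Z$, then $x=y+\nabla\phi(y)$ and
$\nabla\bxi=\nabla^2\phi(y)(\bI-\nabla\bxi)$. So equality holds at $x$.
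On $\Theta^{-1}(Z)$, the area formula gives
$\det(\bI-\nabla\bxi)=0$ a.e., and the inequality holds there as well.

\emph{Step 3. The estimates.} The eigenvalues of $\nabla\bxi$ lie in
$[0,1]$ and do not exceed $\dv\bxi$. By \eqref{A1} and the inequality
between the arithmetic and geometric means,
\[
\dv\bxi\geq3(\det\nabla\bxi)^{1/3}\geq3q^{1/3}(1-\dv\bxi)
\quad\text{a.e.\ in }B_{1-R}.
\]
Thus $\dv\bxi\geq3/4$ a.e.\ in $E$, and
$\dv\bxi\geq\kappa:=3\delta/(1+3\delta)$ a.e.\ in $B_{1-R}$. The
divergence theorem and \eqref{A3} give
\[
\int_{B_{1-R}}(\dv\bxi-\kappa)\,dx
\leq4\pi R-\frac{4\pi}3\kappa(1-R)^3\leq c\delta^2 .
\]
The integrand takes values in $[0,3]$, and $|\nabla\bxi|\leq\dv\bxi$.
Therefore
\[
\int_{B_{1/2}}|\nabla\bxi|^2dx\leq6\int_{B_{1-R}}(\dv\bxi-\kappa)\,dx
+2\kappa^2|B_1|\leq c\delta^2 .
\]
Since $|\bxi|\leq R\leq2\delta$, the lemma is proved.\qed

\end{document}
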